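\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{informal}{Informal Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{The optimal exponent in Schmidt's problem for nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Leng, Sah, and Sawhney showed that a polynomial orbit of degree $k$ on a nilmanifold of dimension $d$ returns to within $N^{-1/d^{O_k(1)}}$ of its starting point by time $N$. For tori, Maynard showed that the best exponent has order $1/d$. We prove that for nilmanifolds the best exponent has order $d^{-\lceil \log_2(k+1)\rceil}$. We also show that the best exponent for the simultaneous small fractional parts of $m$ bracket quadratics $\alpha_i n\lfloor \beta_i n\rfloor$ has order $1/m^2$, and we obtain sharp lower bounds for the density of nil-Bohr sets.
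\end{abstract}

\maketitle

\section{Introduction}
In \cite{LSS}, Leng, Sah, and Sawhney deduced bounds for Szemer\'edi's theorem from the inverse theorem for the Gowers norms and a Diophantine statement, which they call \emph{Schmidt's problem for nilsequences}. In its basic form, the problem asks how closely a polynomial orbit must return to its starting point by time $N$. They proved that if $G/\Gamma$ has degree $k$, dimension $d$, and complexity at most $M$, and $g$ is a polynomial sequence with $g(0)=\id_G$, then
\begin{equation}\label{eq:LSS}
\min_{1\le n\le N} d_{G/\Gamma}(g(n)\Gamma,\Gamma)\ll M^{O_k(d^{O_k(1)})}N^{-1/d^{O_k(1)}}.
\end{equation}
The degree two case is implicit in work of Green and Tao \cite{GT09}, and the degree three case is essentially in \cite{LSS5}. Qualitative recurrence results for bracket polynomials can be found in \cite{BL07,Toi}. The power of $d$ produced by the proof of \eqref{eq:LSS} grows at least linearly in $k$, and the true power is left undetermined.

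When $G/\Gamma$ is a torus, this is the classical problem of making $d$ polynomials simultaneously close to integers. Schmidt \cite{Sch77} obtained an exponent of order $1/d^2$. Maynard \cite{May21} improved this to order $1/d$, which is optimal by a volume argument; see also Lau \cite{Lau}. As far as we know, volume was also the only known obstruction on nilmanifolds, so one might expect Maynard's exponent to hold there too. We show that it does not, and we find the correct exponent.

\begin{informal}
On nilmanifolds of dimension $d$ and derived length $\ell$, the worst-case time for a polynomial orbit to return to within $\varepsilon$ of its starting point is $\varepsilon^{-\Theta(d^\ell)}$.
\end{informal}

\subsection{Main Results}
Our first result is an upper bound for the return time. The terminology is defined in Section 2.

\begin{theorem}\label{thm:upper}
Let $\varepsilon\in(0,1/2)$ and let $G/\Gamma$ be a nilmanifold of degree $k$, dimension $d$, and complexity at most $M$. Let $\ell$ be the derived length of $G$, and put
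$$\Delta=\prod_{i=0}^{\ell-1}\dim\big(G^{(i)}/G^{(i+1)}\big).$$
For every $g\in\poly(\Z,G)$ with $g(0)=\id_G$, there is a positive integer
$$n\le M^{O_k(d^{O_k(1)})}\varepsilon^{-O_k(\Delta)}$$
such that $d_{G/\Gamma}(g(n)\Gamma,\Gamma)\le\varepsilon$.
\end{theorem}

We have $\Delta\le d^\ell$ and $\ell\le\lceil\log_2(k+1)\rceil$. Thus either $N\le M^{O_k(d^{O_k(1)})}$, or the left side of \eqref{eq:LSS} is at most
$$N^{-c_k/d^{\lceil\log_2(k+1)\rceil}}.$$
Our second result shows that this is sharp, already for linear orbits on powers of a single nilmanifold.

\begin{theorem}\label{thm:lower}
Let $\ell\ge1$ and $s=2^{\ell-1}$. There are a nilmanifold $X_\ell$ of degree $s$ and a constant $c_\ell>0$ with the following property. Let $m\ge4^\ell$, write $X_\ell^m=G/\Gamma$, and let $\varepsilon>0$ be sufficiently small in terms of $\ell$ and $m$. Then there are $a\in G$ and an integer $q\ge\varepsilon^{-c_\ell m^\ell}$ such that for all integers $n,x,h$:
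\begin{itemize}
\item[(i)] if $d_{G/\Gamma}(a^n\Gamma,\Gamma)\le\varepsilon$, then $q\mid n$;
\item[(ii)] if $d_{G/\Gamma}(a^{x+jh}\Gamma,a^x\Gamma)\le\varepsilon$ for $j=1,\dots,s$, then $q\mid h$.
\end{itemize}
For $\ell=2$, one may take $X_\ell$ to be the Heisenberg nilmanifold.
\end{theorem}

To combine the two theorems, define the \emph{recurrence exponent} $\sigma(X)$ of a nilmanifold $X=G/\Gamma$ to be the supremum of those $\sigma$ for which
$$\min_{1\le n\le N}d_{G/\Gamma}(g(n)\Gamma,\Gamma)\ll_{X,\sigma}N^{-\sigma}$$
uniformly over $g\in\poly(\Z,G)$ with $g(0)=\id_G$. Let $\sigma_k(d)$ be the infimum of $\sigma(X)$ over nilmanifolds of degree $k$ and dimension at most $d$.

\begin{theorem}\label{thm:exponent}
For each $k\ge1$ we have, as $d\to\infty$,
$$\sigma_k(d)\asymp_k d^{-\lceil\log_2(k+1)\rceil}.$$
Moreover, let $X=G/\Gamma$ be any nilmanifold with $G$ nonabelian. Then $\sigma(X^m)\ll m^{-2}$ as $m\to\infty$, and $\sigma(X^m)\asymp_X m^{-2}$ if $[G,G]$ is abelian.
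\end{theorem}

So tori are the only nilmanifolds whose powers obey Maynard's exponent. Our last main result is an elementary form of the degree two case.

\begin{theorem}\label{thm:bracket}
There are absolute constants $c,C>0$ such that the following hold.
\begin{itemize}
\item[(i)] If $N\ge\exp((2m)^C)$, then for all real $\alpha_1,\beta_1,\dots,\alpha_m,\beta_m$,
$$\min_{1\le n\le N}\max_{1\le i\le m}\|\alpha_i n\lfloor\beta_i n\rfloor\|_{\R/\Z}\le N^{-c/m^2}.$$
\item[(ii)] If $m\ge96$ and $N$ is sufficiently large in terms of $m$, then there are real $\alpha_1,\beta_1,\dots,\alpha_m,\beta_m$ with
$$\min_{1\le n\le N}\max_{1\le i\le m}\|\alpha_i n\lfloor\beta_i n\rfloor\|_{\R/\Z}\ge N^{-C/m^2}.$$
\end{itemize}
\end{theorem}

\begin{remark}
In \cite[Lemma 2.1]{LSS} one also finds a partition of $[N]$ into long progressions on which $g(n)\Gamma$ is nearly constant. Theorem \ref{thm:lower}(ii) shows that the exponent for the diameters in such a partition cannot be better than $O_k(d^{-\lceil\log_2(k+1)\rceil})$. We do not prove a matching result for partitions.
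\end{remark}

\subsection{Discussion on the proofs}
The main new ingredient is the construction behind Theorem \ref{thm:lower}. A condition $\|z\|_{\R/\Z}\le\varepsilon$ normally holds with probability about $\varepsilon$. If, however, $z$ is a positive definite quadratic form in $m$ variables which is already known to be less than $1/2$, then the condition shrinks all $m$ variables at once. We arrange about $m$ such forms so that each one becomes less than $1/2$ just after the previous one has been used. This costs a factor $\varepsilon^{cm^2}$. Feeding the output of this mechanism into itself gives $\varepsilon^{cm^\ell}$. The use of nested sums of squares is modelled on the constructions of Behrend \cite{Beh46} and Rankin \cite{Ran61}, and $\lceil\log_2(k+1)\rceil$ is also the integer in Rankin's bound for progressions of length $k+1$.

The difficulty is that $m$ quadratic forms in $m$ bracketed variables would ordinarily need at least $m^2$ brackets, and a nilmanifold of that dimension gives no gain over the volume bound. We overcome this by realizing all the forms as the coefficients of one polynomial $\kappa(t)y(t)^2$. They are essentially positive definite when the coefficients of $\kappa$ form a moment sequence. Evaluation and interpolation, as in Toom--Cook multiplication, then encode them with only $O(m)$ brackets.

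The proof of Theorem \ref{thm:upper} follows the refinement procedure of \cite{LSS}, which is attributed there to an observation of Green and Tao. One removes a whole abelian quotient at each stage and so avoids an induction on dimension. We run this procedure along the derived series instead of the filtration, and we treat all degrees simultaneously using Maynard's theorem. The constants in \cite{May21} depend on the dimension in an unspecified way, so we also prove a version of that theorem with constants single exponential in the dimension.

\subsection{Organization of the paper}
Section 2 fixes notation and states the version of Maynard's theorem that we use. Section 3 proves Theorem \ref{thm:bracket} and contains the key lemma. We prove Theorem \ref{thm:lower} in Section 4 and Theorem \ref{thm:upper} in Section 5. In Section 6 we deduce Theorem \ref{thm:exponent} and the bounds for nil-Bohr sets. Appendix A contains two auxiliary lemmas, which are used in Appendix B to prove the uniform version of Maynard's theorem.

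\section{Notation}
We write $[N]=\{1,\dots,\lfloor N\rfloor\}$, $e(x)=e^{2\pi ix}$, and $\|x\|_{\R/\Z}=\dist(x,\Z)$. Subscripts on $O(\cdot)$, $\ll$, and $\asymp$ indicate what the implied constants may depend on. Outside Appendix B, $|x|$ is the sup norm of a vector $x$. Our conventions for nilmanifolds are those of \cite{GT12}.

\begin{definition}[Nilmanifolds]
A \emph{nilmanifold of degree $k$ and dimension $d\ge1$} is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group of dimension $d$ and $\Gamma$ is a discrete cocompact subgroup, together with the following data.
\begin{itemize}
\item A filtration $G=G_0=G_1\supseteq\dots\supseteq G_{k+1}=\{\id_G\}$ with $[G_i,G_j]\subseteq G_{i+j}$.
\item A \emph{Mal'cev basis} $X_1,\dots,X_d$ of the Lie algebra $\g$. This means that each $\mathfrak{h}_j=\mathrm{span}(X_{j+1},\dots,X_d)$ is an ideal, each $G_i$ equals some $\exp\mathfrak{h}_j$, each $x\in G$ is uniquely of the form $\exp(t_1X_1)\cdots\exp(t_dX_d)$, and $x\in\Gamma$ exactly when $\psi(x):=(t_1,\dots,t_d)$ lies in $\Z^d$.
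\end{itemize}
It has \emph{complexity at most $M$}, where $M\ge2$, if the structure constants of the basis are rationals of height at most $M$. The set $\poly(\Z,G)$ consists of the sequences $g(n)=\prod_{i=0}^k g_i^{\binom ni}$ with $g_i\in G_i$.
\end{definition}

Any quotient $G/\Gamma$ as above with $G$ of step at most $k$ becomes a nilmanifold of degree $k$ when given the lower central series and a suitable basis; see \cite[Appendix A]{GT12}. Powers of a nilmanifold carry the product filtration and the (suitably ordered) product basis.

\begin{definition}[Metrics]
The metric $d_G$ is the largest metric on $G$ with $d_G(x,y)\le|\psi(xy^{-1})|$. It is right-invariant. We put $d_{G/\Gamma}(x\Gamma,y\Gamma)=\inf_{\gamma\in\Gamma}d_G(x,y\gamma)$.
\end{definition}

On bounded subsets of a fixed $G$, the quantities $d_G(x,y)$ and $|\psi(x)-\psi(y)|$ are comparable \cite[Lemma A.4]{GT12}. For $Y\in\g$, let $|Y|$ be the sup norm in the Mal'cev basis. Right-invariance gives $d_G(\exp Y,\id_G)\le n|\psi(\exp(Y/n))|$ for every $n$, and the right side tends to $|Y|$. Hence
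\begin{equation}\label{eq:metric}
d_{G/\Gamma}(\exp(Y)x\Gamma,x\Gamma)\le|Y|\qquad\text{for all }x\in G.
\end{equation}

\begin{definition}[Derived series]
Put $G^{(0)}=G$ and $G^{(i+1)}=[G^{(i)},G^{(i)}]$, and let $\g^{(i)}$ be the Lie algebra of $G^{(i)}$. The \emph{derived length} is the least $\ell$ for which $G^{(\ell)}$ is trivial.
\end{definition}

By induction $G^{(i)}\subseteq G_{2^i}$. So a nilmanifold of degree $k$ has $2^{\ell-1}\le k$, that is, $\ell\le\lceil\log_2(k+1)\rceil$.

Finally, we record the following result, which is proved in Appendix B. With an unspecified function of $d$ and $k$ in place of $\exp((2d)^{C_k})$, it is due to Maynard \cite[Theorem 1.1]{May21}.

\begin{proposition}[Uniform version of Maynard's theorem]\label{prop:maynard}
For each $k\ge1$ there is $C_k$ such that the following holds. Let $\varepsilon\in(0,1/2)$ and let $f_1,\dots,f_d$ be real polynomials of degree at most $k$ which vanish at $0$. Then there is a positive integer
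$$n\le\exp((2d)^{C_k})\,\varepsilon^{-C_kd}$$
with $\|f_i(n)\|_{\R/\Z}\le\varepsilon$ for all $i$.
\end{proposition}

\section{The bracket quadratic case}
In this section we prove Theorem \ref{thm:bracket}. The lemmas needed for part (ii) are stated in enough generality to be used again in Section 4.

\subsection{Proof of Theorem \ref{thm:bracket}(i)}
Let $\varepsilon\in(0,1/2)$, and let $N_1$ be the bound in Proposition \ref{prop:maynard} for $m$ quadratic polynomials. By Dirichlet's theorem there is a positive integer $q\le(2N_1/\varepsilon)^{2m}$ with
$$\|\alpha_iq\|_{\R/\Z},\ \|\beta_iq\|_{\R/\Z}\le\varepsilon/N_1\qquad\text{for all }i.$$
Let $b_i$ be the integer nearest to $\beta_iq$. For $n\in[N_1]$ we have $\lfloor\beta_iqn\rfloor\in\{b_in,b_in-1\}$, and therefore
$$\|\alpha_iqn\lfloor\beta_iqn\rfloor\|_{\R/\Z}\le\|\alpha_iqb_in^2\|_{\R/\Z}+\varepsilon.$$
By Proposition \ref{prop:maynard}, some $n\in[N_1]$ makes the right side at most $2\varepsilon$ for all $i$. Since $qn\le\exp((2m)^{O(1)})\varepsilon^{-O(m^2)}$, the result follows on taking $2\varepsilon=N^{-c/m^2}$. \qed

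\subsection{The squeezing lemma}
For a polynomial $y(t)=\sum_ay_at^a\in\R[t]$, write $|y|_T=\max_{0\le a<T}|y_a|$. For positive integers $T$ and $K$, define
$$\kappa_{T,K}(t)=\sum_{0\le n<4T}2^{n^2}K^nt^n\in\Z[t].$$

\begin{lemma}[Squeezing lemma]\label{lem:squeeze}
For all positive integers $T$ and $D$ there is $c=c(T,D)\in(0,1/(8D)]$ such that the following holds for every positive integer $K$. Let $y\in\R[t]$ satisfy $|y|_{4T}\le c$. Suppose that for each $0\le j<4T$, the coefficient $z_j$ of $t^j$ in $\kappa_{T,K}\,y^2$ satisfies
$$\dist(z_j,D^{-1}\Z)\le c/K.$$
Then $|y|_T\le K^{-T-1}$.
\end{lemma}

\begin{proof}
For $0\le j<4T$, define a quadratic form on $\R^{4T}$ by
$$Q_j(x)=\sum_{0\le a,b<4T}2^{(j-a-b)^2}x_ax_b.$$
Let $W=\exp(\sqrt{2\log2}\,Z)$, where $Z$ is a standard Gaussian. Then $\E W^n=2^{n^2}$ for every $n\in\Z$, so
$$Q_j(x)=\E\Big[W^j\Big(\sum_ax_aW^{-a}\Big)^2\Big].$$
Thus $Q_j$ is positive definite. Choose $A=A(T)\ge1$ such that, for every $j$, we have $Q_j(x)\ge|x|^2/A$ and the coefficients of $Q_j$ sum to at most $A$. Put $c=1/(8A^3D)$.

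Let $x_a=K^{-a}y_a$ for $0\le a<4T$. We have
$$z_j=\sum_{a+b\le j}2^{(j-a-b)^2}K^{j-a-b}y_ay_b,$$
and $K^jQ_j(x)$ is the same sum taken over all $0\le a,b<4T$. In each additional term, $K^{j-a-b}\le1/K$. Hence
\begin{equation}\label{eq:zj}
|z_j-K^jQ_j(x)|\le Ac^2/K.
\end{equation}
We claim that
\begin{equation}\label{eq:induct}
K^j|x|^2\le2A^2c/K\qquad\text{for }0\le j<4T.
\end{equation}
We argue by induction on $j$. To begin with, we have the weaker bound $K^j|x|^2\le2A^2c$. For $j=0$ this holds since $|x|\le c$, and for $j\ge1$ it is \eqref{eq:induct} for $j-1$. By \eqref{eq:zj},
$$|z_j|\le2A^3c+Ac^2\le\frac3{8D}.$$
The only element of $D^{-1}\Z$ which can lie within $c/K$ of $z_j$ is therefore $0$, and so $|z_j|\le c/K$. A second application of \eqref{eq:zj} gives
$$K^j|x|^2\le AK^jQ_j(x)\le A(c+Ac^2)/K\le2A^2c/K.$$
This proves \eqref{eq:induct}. Taking $j=4T-1$, we get $|x|\le K^{-2T}$. Thus $|y_a|\le K^{a-2T}\le K^{-T-1}$ for $a<T$.
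\end{proof}

We now iterate the lemma, and replace polynomials by their values at $m$ points.

\begin{proposition}\label{prop:chain}
Let $\ell,E\ge1$ and $m\ge4^\ell$ be integers, and put $T=\lfloor m/4^\ell\rfloor$. There is $c'=c'(\ell,m,E)>0$ such that for every integer $K\ge1/c'$ there are real numbers $\alpha_\tau$ and integers $\kappa_{i,\tau}$, for $\tau\in[m]$ and $1\le i<\ell$, with the following property. Suppose that $n\in\Z$, and that real numbers $y_{i,\tau}$, for $\tau\in[m]$ and $0\le i<\ell$, satisfy $|y_{i,\tau}|\le c'/K$ and
\begin{equation}\label{eq:chain}
y_{0,\tau}\equiv n\alpha_\tau,\qquad y_{i,\tau}\equiv\kappa_{i,\tau}y_{i-1,\tau}^2\quad(1\le i<\ell)\pmod{E^{-1}\Z}.
\end{equation}
Then $K^{T^\ell}$ divides $n$.
\end{proposition}

\begin{proof}
Let $D=(m-1)!\,E$. By Newton interpolation, a polynomial of degree less than $m$ whose values on $[m]$ lie in $E^{-1}\Z$ belongs to $D^{-1}\Z[t]$. For $0\le i<\ell$ put
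$$T_i=4^iT,\qquad K_i=K^{T^{\ell-1-i}},$$
and let $c$ be the least of the constants $c(T_i,D)$ from Lemma \ref{lem:squeeze}. Choose $c'\le c$ so small that a polynomial of degree less than $m$ which is bounded by $c'$ on $[m]$ has all its coefficients bounded by $c$. Define
$$\alpha(t)=\frac1D\sum_{0\le a<T}K_0^{-a-1}t^a,\qquad\kappa_i(t)=\kappa_{T_{i-1},K_i}(t)\quad(1\le i<\ell),$$
and set $\alpha_\tau=\alpha(\tau)$ and $\kappa_{i,\tau}=\kappa_i(\tau)$. Note that $\deg\kappa_i<T_i$.

Given $n$ and the $y_{i,\tau}$, let $Y_i$ be the polynomial of degree less than $m$ with $Y_i(\tau)=y_{i,\tau}$ for $\tau\in[m]$. All coefficients of $Y_i$ are at most $c/K<1/D$ in absolute value. Put $F_0=n\alpha$ and $F_i=\kappa_iY_{i-1}^2$ for $i\ge1$. We claim that
\begin{equation}\label{eq:polycong}
Y_i-F_i\in D^{-1}\Z[t]\qquad\text{and}\qquad\deg Y_i<2T_i.
\end{equation}
Indeed, $\deg F_0<T_0$, and for $i\ge1$ we have $\deg F_i<T_i+4T_{i-1}=2T_i$ by induction. Since $2T_i\le m$, the polynomial $Y_i-F_i$ has degree less than $m$, and the first assertion follows from \eqref{eq:chain}. The coefficients of $Y_i$ of index at least $2T_i$ then lie in $D^{-1}\Z$ and are smaller than $1/D$, so they vanish.

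Next, we show by downward induction that $|Y_i|_{T_i}\le c/K_i$. This is known for $i=\ell-1$, as $K_{\ell-1}=K$. Suppose it holds for some $i\ge1$. By \eqref{eq:polycong}, the first $T_i=4T_{i-1}$ coefficients of $\kappa_iY_{i-1}^2$ are within $c/K_i$ of $D^{-1}\Z$. Lemma \ref{lem:squeeze} now gives
$$|Y_{i-1}|_{T_{i-1}}\le K_i^{-T-1}\le c/K_{i-1},$$
because $K_i\ge K\ge1/c$ and $K_{i-1}=K_i^T$.

In particular $|Y_0|_T\le c/K_0$. Combining this with \eqref{eq:polycong} for $i=0$, we obtain
$$\|nK_0^{-a-1}\|_{\R/\Z}\le Dc/K_0<1/K_0\qquad\text{for }0\le a<T.$$
If $K_0^a$ divides $n$, this inequality forces $K_0^{a+1}$ to divide $n$. Hence $K_0^T=K^{T^\ell}$ divides $n$.
\end{proof}

\subsection{Finishing the proof}
We now prove Theorem \ref{thm:bracket}(ii). Let $T=\lfloor m/96\rfloor\ge m/192$, and put $\varepsilon=N^{-6/T^2}$ and $K=\lfloor\varepsilon^{-1/4}\rfloor$. Apply Proposition \ref{prop:chain} with $\ell=2$, $E=1$, and $\lfloor m/6\rfloor$ in place of $m$. For each $\tau$, write $\alpha=\alpha_\tau$ and $\kappa=\kappa_{1,\tau}$, and consider the six bracket quadratics
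$$\lambda\alpha^2n\lfloor n\rfloor,\qquad2\lambda\omega\alpha n\lfloor\omega\alpha n\rfloor\qquad(\lambda\in\{1,\kappa\},\ \omega\in\{1,-1\}).$$
This gives at most $m$ bracket quadratics in total, and we pad the list with zeros.

Suppose that all of them are within $\varepsilon$ of an integer at some $n\ge1$. For a given $\tau$, choose $\omega$ so that $\omega\alpha n-\lfloor\omega\alpha n\rfloor=\|\alpha n\|_{\R/\Z}$. Squaring gives
$$\lambda\|\alpha n\|_{\R/\Z}^2\equiv\lambda\alpha^2n\lfloor n\rfloor-2\lambda\omega\alpha n\lfloor\omega\alpha n\rfloor\pmod1,$$
so the left side is within $2\varepsilon$ of an integer. The case $\lambda=1$ shows that there is $y_{0,\tau}\equiv\alpha n\pmod 1$ with $|y_{0,\tau}|=\|\alpha n\|_{\R/\Z}\le\sqrt{2\varepsilon}$. The case $\lambda=\kappa$ shows that there is $y_{1,\tau}\equiv\kappa y_{0,\tau}^2\pmod 1$ with $|y_{1,\tau}|\le2\varepsilon$. For large $N$ both bounds are at most $c'/K$. Proposition \ref{prop:chain} then gives
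$$n\ge K^{T^2}\ge\varepsilon^{-T^2/5}>N,$$
as required. \qed

\section{The general lower bound}
We now prove Theorem \ref{thm:lower}. The task is to find one nilmanifold, independent of the integers $\kappa_{i,\tau}$, which detects the congruences \eqref{eq:chain}. Bracket polynomials can always be represented on nilmanifolds \cite{BL07}, but we need to control the step exactly. We use a subgroup of the classical group of triangular polynomial automorphisms.

\subsection{The nilmanifold construction}
Give the variables $u_0,\dots,u_{\ell-1}$ the weights $1,2,\dots,2^{\ell-1}=s$. Let $V_w$ be the space of real polynomials in these variables of weighted degree at most $w$, with $V_{-1}=0$. Let $J_\ell$ be the set of maps $\phi\colon\R^\ell\to\R^\ell$ of the form
$$\phi(u)=\big(u_0+p_0(u),\dots,u_{\ell-1}+p_{\ell-1}(u)\big),\qquad p_i\in V_{2^i-1}.$$
Note that $p_i$ depends only on $u_0,\dots,u_{i-1}$. Let $\Gamma_\ell\subseteq J_\ell$ consist of the maps with integer coefficients.

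\begin{lemma}\label{lem:group}
Under composition, $J_\ell$ is a connected, simply connected nilpotent Lie group of step at most $s$. The set $\Gamma_\ell$ is a discrete cocompact subgroup, and each of its elements permutes $\Z^\ell$.
\end{lemma}

\begin{proof}
By expanding monomials, we see that a polynomial map $\phi$ lies in $J_\ell$ if and only if
\begin{equation}\label{eq:flag}
f\circ\phi-f\in V_{w-1}\qquad\text{for all }w\ge0\text{ and }f\in V_w.
\end{equation}
Each $\phi\in J_\ell$ has a polynomial inverse, found by solving for $u_0,u_1,\dots$ in turn. The inverse has integer coefficients if $\phi$ does. Condition \eqref{eq:flag} is preserved by compositions and inverses, so $J_\ell$ and $\Gamma_\ell$ are groups, and $\Gamma_\ell$ permutes $\Z^\ell$. The coefficients of the $p_i$ identify $J_\ell$ with a Euclidean space, in which the group operations are polynomial and $\Gamma_\ell$ is discrete.

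The group $J_\ell$ acts faithfully on $V_s$. By \eqref{eq:flag} it acts trivially on the $s+1$ successive quotients of the flag $V_{-1}\subseteq V_0\subseteq\dots\subseteq V_s$. Hence it has step at most $s$.

Finally, let $r\in V_{2^i-1}$ have integer coefficients. Composing $\phi$ on the right with the element of $\Gamma_\ell$ which adds $r(u)$ to $u_i$ replaces $p_i$ by $p_i+r$ and leaves $p_0,\dots,p_{i-1}$ unchanged. Doing this for $i=0,\dots,\ell-1$ in turn moves all coefficients into $[0,1)$. So $\Gamma_\ell$ is cocompact.
\end{proof}

We let $X_\ell=J_\ell/\Gamma_\ell$, with the lower central series and a fixed Mal'cev basis. For $\ell=2$, the elements of $J_\ell$ are the maps $(u_0,u_1)\mapsto(u_0+x,u_1+yu_0+z)$, so $X_2$ is the Heisenberg nilmanifold.

Given $\alpha\in\R$ and integers $\kappa_1,\dots,\kappa_{\ell-1}$, define
$$\Psi(u)=(u_0,\ u_1-\kappa_1u_0^2,\ \dots,\ u_{\ell-1}-\kappa_{\ell-1}u_{\ell-2}^2),\qquad S_\alpha(u)=(u_0+\alpha,u_1,\dots,u_{\ell-1}).$$
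Both $\Psi$ and $\Psi^{-1}$ are polynomial maps with integer coefficients, and composition with either preserves each $V_w$. By \eqref{eq:flag}, conjugation by $\Psi$ preserves $J_\ell$. Since $S_\alpha\in J_\ell$, we obtain an element
\begin{equation}\label{eq:defa}
a(\alpha,\kappa):=\Psi^{-1}\circ S_\alpha\circ\Psi\in J_\ell.
\end{equation}
As $\Psi$ permutes $\Z^\ell$, we have $a(\alpha,\kappa)^n(\Z^\ell)=\Psi^{-1}(S_{n\alpha}(\Z^\ell))$. In other words,
\begin{equation}\label{eq:twisted}
a(\alpha,\kappa)^n(\Z^\ell)=\{y\in\R^\ell:\ y_0\equiv n\alpha,\ \ y_i\equiv\kappa_iy_{i-1}^2\ (1\le i<\ell)\pmod1\}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:lower}}
Implied constants in this proof may depend on $\ell$ and $m$. Apply Proposition \ref{prop:chain} with $E=s!$ and $K=\lfloor\varepsilon^{-1/2}\rfloor$. Let $a=(a_\tau)_{\tau\in[m]}\in G=J_\ell^m$, where $a_\tau$ is defined by \eqref{eq:defa} from $\alpha_\tau$ and $\kappa_{1,\tau},\dots,\kappa_{\ell-1,\tau}$. Put $q=K^{T^\ell}$. Since $T\ge m/(2\cdot4^\ell)$, we have
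$$q\ge\varepsilon^{-T^\ell/3}\ge\varepsilon^{-c_\ell m^\ell}.$$
Any quantity which is $O(\varepsilon)$ is at most $c'/K$ when $\varepsilon$ is small. So in each part it suffices to find a solution of \eqref{eq:chain} with all $y_{i,\tau}=O(\varepsilon)$, where $h$ takes the place of $n$ in part (ii). We may do this for one $\tau$ at a time, and we drop $\tau$ from the numbers $\alpha_\tau$, $\kappa_{i,\tau}$, and $y_{i,\tau}$.

For (i), the hypothesis gives $a_\tau^n=b\gamma$, where $\gamma\in\Gamma_\ell$ and the coefficients of $b-\id$ are $O(\varepsilon)$. The point $y=b(0)$ has size $O(\varepsilon)$ and lies in $b(\Z^\ell)=a_\tau^n(\Z^\ell)$. By \eqref{eq:twisted}, it satisfies \eqref{eq:chain}.

For (ii), the hypothesis gives
$$a_\tau^{x+jh}(\Z^\ell)=b_ja_\tau^x(\Z^\ell)\qquad(0\le j\le s),$$
where the coefficients of $b_j-\id$ are $O(\varepsilon)$. By \eqref{eq:twisted}, the set $a_\tau^x(\Z^\ell)$ contains a point $v\in[0,1)^\ell$. Put $v(j)=b_j(v)=v+O(\varepsilon)$. Using \eqref{eq:twisted} again, we have $v_i(j)\equiv f_i(j)\pmod1$, where
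$$f_0(j)=(x+jh)\alpha,\qquad f_i(j)=\kappa_iv_{i-1}(j)^2\quad(i\ge1).$$

We claim that on $\{0,\dots,s\}$, both $f_i$ and $v_i$ agree with real polynomials of degree at most $2^i$. For $f_i$ this is clear when $i=0$, and follows from the claim for $v_{i-1}$ when $i\ge1$. Any finite difference of $v_i$ of order $2^i+1$ is then an integer. It is also $O(\varepsilon)$, so it vanishes. This proves the claim for $v_i$.

Let $y_i$ be the coefficient of $j^{2^i}$ in $v_i$. The finite difference of $v_i$ of order $2^i$ equals $(2^i)!\,y_i$. It is $O(\varepsilon)$, and it is congruent modulo $1$ to the same difference of $f_i$. The latter is $h\alpha$ if $i=0$, and $(2^i)!\,\kappa_iy_{i-1}^2$ if $i\ge1$. Since $(2^i)!$ divides $E$, the numbers $y_i$ satisfy \eqref{eq:chain} with $h$ in place of $n$. \qed

\section{The general upper bound}
In this section we prove Theorem \ref{thm:upper}. We work in the Lie algebra throughout, using the following lemma.

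\begin{lemma}\label{lem:lattice}
Let $G/\Gamma$ have degree $k$, dimension $d$, and complexity at most $M$. There is a Lie subring $L\subseteq\g$ such that $\exp(L)\subseteq\Gamma$ and each $\g^{(i)}$ is spanned by elements of $L$ of norm at most $M^{O_k(d^3)}$.
\end{lemma}

\begin{proof}
Let $D\le M^{d^3}$ be a common denominator of the structure constants. Let $D'=O_k(1)$ be a common denominator of the coefficients in the Baker--Campbell--Hausdorff formula up to length $k$. Put $Z_j=DD'X_j$, and let $L$ be the $\Z$-span of $Z_1,\dots,Z_d$. Then $[L,L]\subseteq D'L$. As $G$ has step at most $k$, it follows that $\exp(L)$ is a group.

Suppose that $Y\in L\cap\mathfrak{h}_{j-1}$, and let $t\in\Z$ be its $Z_j$-coordinate. Since $\mathfrak{h}_j$ is an ideal, $\exp(-tZ_j)\exp(Y)\in\exp(L\cap\mathfrak{h}_j)$. By induction, each element of $\exp(L)$ is a product of integer powers of the $\exp(Z_j)$, and so lies in $\Gamma$.

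By induction on $i$, the space $\g^{(i)}$ is spanned by iterated brackets of $2^i$ of the $Z_j$. These lie in $L$ and vanish if $2^i>k$. Since $|[Y,Y']|\le d^2M|Y||Y'|$, their norms are at most $(d^2MDD')^k\le M^{O_k(d^3)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $L$ be as in Lemma \ref{lem:lattice}, and let $A\ge1$ be the bound for the norms in that lemma. Put $d_i=\dim(\g^{(i)}/\g^{(i+1)})$. We prove the following by downward induction on $0\le i\le\ell$.

\emph{Claim.} There is $N_i\ge1$ with
\begin{equation}\label{eq:Ni}
\log N_i\ll_kd^{O_k(1)}\log M+d_i\cdots d_{\ell-1}\log(1/\varepsilon)
\end{equation}
such that for every polynomial $P\colon\R\to\g^{(i)}$ of degree at most $k^{i+2}$ with $P(0)=0$, some $n\in[N_i]$ satisfies
$$d_{G/\Gamma}(\exp(P(n))\Gamma,\Gamma)\le(\ell-i)\varepsilon/\ell.$$

By the Baker--Campbell--Hausdorff formula, $\log g(n)$ is a polynomial in $n$ of degree at most $k^2$. So the case $i=0$ gives the theorem. For $i=\ell$ we may take $N_\ell=1$.

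Suppose that $i<\ell$ and that the claim holds for $i+1$. Write $\nu=k^{i+2}$. Choose $U_1,\dots,U_{d_i}\in L\cap\g^{(i)}$ of norm at most $A$ whose images form a basis of $\g^{(i)}/\g^{(i+1)}$. Then
$$P(n)\equiv\sum_{j=1}^{d_i}\sum_{r=1}^\nu\alpha_{jr}n^rU_j\pmod{\g^{(i+1)}}$$
for some real numbers $\alpha_{jr}$. Put
$$\delta=\frac{\varepsilon}{\ell\nu dAN_{i+1}^\nu}.$$
We apply Proposition \ref{prop:maynard} to the $\nu d_i$ monomials $\alpha_{jr}n^r$. This gives a positive integer
$$q\le Q:=\exp((2\nu d_i)^{C_\nu})\,\delta^{-C_\nu\nu d_i}$$
such that $\alpha_{jr}q^r=b_{jr}+\theta_{jr}$ with $b_{jr}\in\Z$ and $|\theta_{jr}|\le\delta$. Let
$$b(n)=\sum_{j,r}b_{jr}n^rU_j,\qquad\theta(n)=\sum_{j,r}\theta_{jr}n^rU_j,$$
and define $\tilde P$ by the factorization
$$\exp(P(qn))=\exp(\theta(n))\exp(\tilde P(n))\exp(b(n)).$$
By the Baker--Campbell--Hausdorff formula, $\tilde P$ is a polynomial of degree at most $k\nu$ with $\tilde P(0)=0$, and
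$$\tilde P(n)\equiv P(qn)-\theta(n)-b(n)\equiv0\pmod{\g^{(i+1)}}.$$
The claim for $i+1$ therefore provides $n\in[N_{i+1}]$ with
$$d_{G/\Gamma}(\exp(\tilde P(n))\Gamma,\Gamma)\le(\ell-i-1)\varepsilon/\ell.$$
For this $n$ we have $\exp(b(n))\in\exp(L)\subseteq\Gamma$, and $|\theta(n)|\le\varepsilon/\ell$ by the choice of $\delta$. By \eqref{eq:metric},
$$d_{G/\Gamma}(\exp(P(qn))\Gamma,\Gamma)\le(\ell-i)\varepsilon/\ell.$$
We may thus take $N_i=QN_{i+1}$. Then
$$\log N_i\ll_kd^{O_k(1)}\log M+d_i\big(\log(1/\varepsilon)+\log N_{i+1}\big).$$
Since there are only $\ell=O_k(1)$ stages, \eqref{eq:Ni} follows.
\end{proof}

\section{Recurrence exponents and nil-Bohr sets}

\subsection{Proof of Theorem \ref{thm:exponent}}
Let $\ell=\lceil\log_2(k+1)\rceil$. Theorem \ref{thm:upper} gives $\sigma_k(d)\gg_kd^{-\ell}$. In the other direction, apply Theorem \ref{thm:lower}(i) with $\varepsilon=N^{-2/(c_\ell m^\ell)}$ and $N$ large. Then $q>N$, so
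$$\sigma(X_\ell^m)\le\frac{2}{c_\ell m^\ell}.$$
As $2^{\ell-1}\le k$, we may regard $X_\ell^m$ as having degree $k$. Taking $m=\lfloor d/\dim X_\ell\rfloor$ gives $\sigma_k(d)\ll_kd^{-\ell}$.

Now let $X=G/\Gamma$ with $G$ nonabelian. If $[G,G]$ is abelian, then Theorem \ref{thm:upper} gives $\sigma(X^m)\gg_Xm^{-2}$. It remains to prove that $\sigma(X^m)\ll m^{-2}$.

By taking a longest nonzero iterated bracket of elements of the ring $L$ from Lemma \ref{lem:lattice}, we find $U,U'\in L$ such that $[U,U']$ is nonzero and central. There is then an injective homomorphism of Lie groups $\iota\colon J_2\to G$ which sends the two standard generators of $\Gamma_2$ to $\exp U$ and $\exp U'$. The discrete group $\Gamma'=\iota^{-1}(\Gamma)$ contains the cocompact group $\Gamma_2$, and so contains it with finite index. Every element of $\Gamma'$ has a positive power in $\Gamma_2$, and hence has rational coefficients. Since $\Gamma'$ is a finite union of cosets $\Gamma_2\gamma$, and $\Gamma_2$ acts by integral affine maps, there is a positive integer $E_0$ with $\gamma(0)\in E_0^{-1}\Z^2$ for all $\gamma\in\Gamma'$.

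Construct $a\in J_2^m$ as in Section 4.2, but with $E=E_0^2$. The map $(J_2/\Gamma')^m\to X^m$ induced by $\iota$ is an injective immersion of a compact manifold, so it is bi-Lipschitz onto its image. Suppose that $\iota(a)^n\Gamma^m$ is within $\varepsilon$ of $\Gamma^m$. Then for each $\tau$ we have $a_\tau^n=b\gamma$, where $\gamma\in\Gamma'$ and the coefficients of $b-\id$ are $O_{X,m}(\varepsilon)$. The point $y=b(0)$ has size $O_{X,m}(\varepsilon)$, and by \eqref{eq:defa},
$$\Psi(y)=S_{n\alpha_\tau}\Psi(\gamma^{-1}(0))\in(n\alpha_\tau,0)+E^{-1}\Z^2.$$
So \eqref{eq:chain} holds. For small $\varepsilon$, Proposition \ref{prop:chain} shows that $n$ is divisible by $K^{T^2}\ge\varepsilon^{-T^2/3}$, where $T=\lfloor m/16\rfloor$. As above, this gives $\sigma(X^m)\ll m^{-2}$. \qed

\subsection{The density of nil-Bohr sets}
A Bohr set of dimension $d$ and radius $\varepsilon$ has density at least $\varepsilon^d$. The following is the sharp analogue for the nil-Bohr set
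$$B(g,\varepsilon)=\{n\in\Z:d_{G/\Gamma}(g(n)\Gamma,\Gamma)\le\varepsilon\}.$$

\begin{corollary}
Let $\ell=\lceil\log_2(k+1)\rceil$. For $G/\Gamma$, $g$, and $\varepsilon$ as in Theorem \ref{thm:upper}, the set $B(g,\varepsilon)$ has lower density at least
$$M^{-O_k(d^{O_k(1)})}\varepsilon^{O_k(d^\ell)}.$$
Conversely, for every large $d$ there is a nilmanifold of degree $k$ and dimension at most $d$ on which, for every sufficiently small $\varepsilon$, some $B(g,\varepsilon)$ with $g(0)=\id_G$ has upper density at most $\varepsilon^{c_kd^\ell}$.
\end{corollary}

\begin{proof}
Let $N_0$ be the bound in Theorem \ref{thm:upper}. For each $r\in[N/N_0]$, apply that theorem to the polynomial sequence $n\mapsto g(rn)$. This gives $n\in[N_0]$ with $rn\in B(g,\varepsilon)\cap[N]$. Each integer arises from at most $N_0$ values of $r$, so the lower density is at least $N_0^{-2}$. The converse is Theorem \ref{thm:lower}(i) with $m=\lfloor d/\dim X_\ell\rfloor$.
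\end{proof}

\appendix

\section{Auxiliary lemmas}
The first lemma is Weyl's inequality in the form \cite[Proposition 4.3]{GT12}. It is stated there for coefficients in the binomial basis, and passing to monomials only multiplies $q$ by $k!$.

\begin{lemma}\label{lem:weyl}
For each $k\ge1$ there is $B=B(k)\ge2$ such that the following holds. If $N$ is a positive integer, $\delta\in(0,1/2]$, and
$$\big|\E_{n\in[N]}e(\beta_1n+\dots+\beta_kn^k)\big|\ge\delta,$$
then there is a positive integer $q\le\delta^{-B}$ with $\|q\beta_j\|_{\R/\Z}\le\delta^{-B}N^{-j}$ for $1\le j\le k$.
\end{lemma}

The second lemma is a version of Maynard's expansion lemma for fractions with distinct denominators \cite{May21}, and the choice of $g$ in the proof is taken from there. We use Rankin's trick in place of the divisor bound, so that $Q$ need only be single exponential in $u$.

\begin{lemma}\label{lem:expand}
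For each $\eta\in(0,1/16)$ there is $C(\eta)$ such that the following holds. Let $u$ be a positive integer and let $Q\ge\exp((2u)^{C(\eta)})$. Let $\mathcal{B}$ be a set of at least $Q^{8\eta}$ elements of an abelian group, whose orders are distinct and at most $Q$. Then there are at least $\frac12Q^{2\eta u}$ distinct sums $b_1+\dots+b_u$ with $b_i\in\mathcal{B}$.
\end{lemma}

\begin{proof}
A positive integer $L\le Q^u$ has at most $2u\log Q$ prime factors. Hence
$$\sum_{h\mid L}h^{-\eta/2}\le\prod_{p\mid L}(1-p^{-\eta/2})^{-1}\le\exp\big(O_\eta((u\log Q)^{1-\eta/2})\big)\le Q^{\eta^2},$$
provided $C(\eta)$ is large enough. It follows that
\begin{equation}\label{eq:divisors}
\#\{h\le Q:h\mid L\}\le Q^{\eta/2+\eta^2}\le Q^\eta,\qquad\sum_{h\mid L,\ h>Q^\eta}h^{-4\eta}\le Q^{-2\eta^2}\le\frac1{2u}.
\end{equation}

Let $\mathcal{B}_g$ be the set of elements of $\mathcal{B}$ whose order is divisible by $g$. Choose a positive integer $g$ which maximizes $g^{4\eta}|\mathcal{B}_g|$. Then $g\le Q$, so $|\mathcal{B}_g|\ge Q^{4\eta}$. Moreover $|\mathcal{B}_{gh}|\le h^{-4\eta}|\mathcal{B}_g|$ for every $h\ge1$.

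Choose $b_1,\dots,b_u\in\mathcal{B}_g$ independently and uniformly at random. Let $gr_i$ be the order of $b_i$, and let $L_i=\prod_{j\ne i}gr_j$. Call the tuple \emph{good} if $\gcd(r_i,L_i)\le Q^\eta$ for every $i$. Conditioning on the $b_j$ with $j\ne i$ and using \eqref{eq:divisors}, we see that the $i$th condition fails with probability at most $1/(2u)$. So there are at least $\frac12Q^{4\eta u}$ good tuples.

Now fix the sum $b_1+\dots+b_u$ of a good tuple, and let $v\le Q^u$ be its order. The order of $b_i$ divides $vL_i$, so $r_i/\gcd(r_i,L_i)$ divides $v$. By \eqref{eq:divisors}, there are at most $Q^{2\eta}$ possibilities for $r_i$, and $r_i$ determines $b_i$. Thus each sum comes from at most $Q^{2\eta u}$ good tuples, and the lemma follows.
\end{proof}

\section{A proof of the uniform version of Maynard's theorem}
In this section we prove Proposition \ref{prop:maynard}. The strategy is that of Maynard \cite{May21}. Following a suggestion made there, we combine it with theta functions as in \cite[Appendix A]{GT09}. Here $|x|$ denotes the Euclidean norm.

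Let $B$ be as in Lemma \ref{lem:weyl}, and put
$$\eta=\frac1{64B},\qquad C=200B,\qquad H=\max\big(\exp((2d)^{C'}),1/\varepsilon\big),\qquad R=H^{1/2},$$
where $C'$ is sufficiently large in terms of $k$. Whenever we use that $H$ is large, the bound $H\ge\exp((2d)^{C'})$ suffices.

Let $\Lambda$ be a lattice of full rank in a Euclidean space $V$ of dimension at most $d$, and let $\Lambda^*$ be its dual. For a subspace $W$ spanned by elements of $\Lambda^*$, define
$$\gamma(W)=\frac{H^{\dim W}}{\det(W\cap\Lambda^*)},\qquad\text{and put}\qquad\Phi(\Lambda)=\sup_W\gamma(W).$$
Here $\gamma(\{0\})=1$, so $\Phi(\Lambda)\ge1$. We deduce Proposition \ref{prop:maynard} from the following.

\begin{lemma}\label{lem:iteration}
Suppose that $\Phi(\Lambda)\le H^{3d}$, and let $P(n)=\sum_{j=1}^k\alpha_jn^j$ with $\alpha_j\in V$. Then there is a positive integer $n\le\Phi(\Lambda)^C$ with $\dist(P(n),\Lambda)\le R+\dim V$.
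\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:maynard} assuming Lemma \ref{lem:iteration}]
Take $\Lambda=H^2\Z^d$ and $P=H^2(f_1,\dots,f_d)$. Every sublattice of $\Z^d$ has determinant at least $1$, so $\Phi(\Lambda)\le H^{3d}$. We obtain $n\le H^{3Cd}$ with $\|f_i(n)\|_{\R/\Z}\le(R+d)/H^2\le\varepsilon$ for all $i$.
\end{proof}

Before proving the lemma, we record two estimates. Let $\Xi\subseteq\Lambda^*$ consist of vectors of length at most $\rho$, and suppose that its span $W$ has dimension $r$. Every point of $W$ is within $r\rho$ of $W\cap\Lambda^*$. So the Voronoi cells of $W\cap\Lambda^*$ around the points of $\Xi$ lie in a cube of side $4d\rho$. Comparing volumes gives
\begin{equation}\label{eq:count}
|\Xi|\le(4d\rho/H)^r\gamma(W).
\end{equation}
Also $\det(W\cap\Lambda^*)\le\rho^r$ by Hadamard's inequality, and therefore
\begin{equation}\label{eq:gain}
\gamma(W)\ge H^{1/2}\qquad\text{if }\rho\le R\text{ and }r\ge1.
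\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:iteration}]
We induct on $\dim V$, the case $V=\{0\}$ being trivial. Write $\Phi=\Phi(\Lambda)$ and $N=\lfloor\Phi^C\rfloor\ge\Phi^C/2$. We may assume that $\dist(P(n),\Lambda)>R$ for every $n\in[N]$.

\medskip\noindent
\textbf{Step 1: Finding many relations.} By \eqref{eq:count}, for $\rho\ge1$ there are at most $\rho^d\Phi$ elements of $\Lambda^*$ of length at most $\rho$. Hence
$$Z:=\sum_{\xi\in\Lambda^*}e^{-\pi|\xi|^2/2}\le\Phi\sum_{j\ge0}(j+1)^de^{-\pi j^2/2}\le H^{4d}.$$
By Poisson summation,
$$\Theta(x):=\sum_{\xi\in\Lambda^*}e^{-\pi|\xi|^2}e(\xi\cdot x)=\det(\Lambda)\sum_{\lambda\in\Lambda}e^{-\pi|x-\lambda|^2}.$$
If $\dist(x,\Lambda)>R$, then a second application of Poisson summation gives
$$\Theta(x)\le e^{-\pi H/2}\det(\Lambda)\sum_{\lambda\in\Lambda}e^{-\pi|x-\lambda|^2/2}\le e^{-\pi H/2}2^{d/2}Z\le\frac14.$$
The terms with $|\xi|>R$ in the definition of $\Theta$ contribute at most $e^{-\pi H/2}Z\le1/4$, and the term $\xi=0$ contributes $1$. Averaging $\Theta(P(n))$ over $n\in[N]$, we find that
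$$\sum_{\xi\in\Lambda^*,\ 0<|\xi|\le R}|S(\xi)|\ge\frac12,\qquad\text{where }S(\xi)=\E_{n\in[N]}e(\xi\cdot P(n)).$$
Since $\sum_{j\ge1}2^{1-j}\cdot2^{j/2}/16<1/2$, there is $\delta\in\{1/2,1/4,\dots\}$ such that the set $\Xi$ of these $\xi$ with $\delta<|S(\xi)|\le2\delta$ has size at least $\delta^{-1/2}/16$. Put $Q=\delta^{-B}$. By \eqref{eq:count} and \eqref{eq:gain},
\begin{equation}\label{eq:sizes}
Q^{1/(2B)}/16\le|\Xi|\le\Phi,\qquad\Phi\ge H^{1/2},\qquad\text{and so}\qquad Q\le\Phi^{4B}.
\end{equation}
By Lemma \ref{lem:weyl}, for each $\xi\in\Xi$ we may write
\begin{equation}\label{eq:relations}
\xi\cdot\alpha_j=b_j(\xi)+\theta_j(\xi),\qquad|\theta_j(\xi)|\le QN^{-j}\qquad(1\le j\le k),
\end{equation}
where $b(\xi)=(b_j(\xi))_j\in\Q^k$ has order $q(\xi)\le Q$ modulo $\Z^k$.

\medskip\noindent
\textbf{Step 2: Finding a common denominator.} We claim that there is a nonempty set $\Xi'\subseteq\Xi$ on which $q(\xi)$ is constant and whose span $W$ satisfies
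\begin{equation}\label{eq:cheap}
Q\le\gamma(W)^{8B}.
\end{equation}
If $Q\le H$, then any single element of $\Xi$ will do, by \eqref{eq:gain}. So suppose that $Q>H$, in which case $|\Xi|\ge Q^{16\eta}$ by \eqref{eq:sizes}. If some value of $q(\xi)$ occurs at least $Q^{8\eta}=Q^{1/(8B)}$ times, then \eqref{eq:cheap} follows from \eqref{eq:count}. Otherwise $q(\xi)$ takes at least $Q^{8\eta}$ distinct values. We show that this is impossible.

Let $u$ be the least positive integer with $Q^{2\eta u}>2\Phi$. Since $2\Phi\le Q^{4d}$, we have $u\le3d/\eta$. By minimality and \eqref{eq:sizes}, we also have $Q^u\le(2\Phi)^{32B}Q\le\Phi^{68B}$. As $2u\le H^{1/2}\le\Phi$, this gives
\begin{equation}\label{eq:Nlarge}
2uQ^{2u+1}\le\Phi^{141B}<N.
\end{equation}
Because $Q>H$, Lemma \ref{lem:expand} applies in $(\Q/\Z)^k$. It shows that the sums $b(\xi_1)+\dots+b(\xi_u)$ with $\xi_i\in\Xi$ take more than $\Phi$ values. On the other hand, $uR\le H/(4d)$, so by \eqref{eq:count} the sums $\xi_1+\dots+\xi_u$ take at most $\Phi$ values. Thus two tuples have the same sum of the $\xi_i$ but different sums of the $b(\xi_i)$. In some coordinate, the latter sums differ by a nonzero rational number with denominator at most $Q^{2u}$. By \eqref{eq:relations}, this number is at most $2uQ/N$ in absolute value. This contradicts \eqref{eq:Nlarge}.

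\medskip\noindent
\textbf{Step 3: Passing to a subspace.} Let $q$ be the value of $q(\xi)$ on $\Xi'$, and write $\gamma=\gamma(W)$. Choose a basis $\xi_1,\dots,\xi_r\in\Xi'$ of $W$. The lattice that it generates has determinant between $H^r/\gamma$ and $R^r$. Its index $I$ in $W\cap\Lambda^*$ is therefore at most $\gamma$, and the vectors of the dual basis in $W$ have length at most $R^{r-1}\gamma/H^r\le\gamma$. Let $v_j\in W$ be determined by $\xi_i\cdot v_j=\theta_j(\xi_i)$ for $1\le i\le r$. By \eqref{eq:relations} and \eqref{eq:cheap},
$$|v_j|\le d\gamma^{8B+1}N^{-j}.$$

Put $p=qI\le\gamma^{8B+1}$. Then $\xi\mapsto\xi\cdot p^j(\alpha_j-v_j)$ is integer-valued on $W\cap\Lambda^*$. As $W\cap\Lambda^*$ is a direct summand of $\Lambda^*$, this homomorphism extends to an integer-valued homomorphism on $\Lambda^*$, which is given by some $\lambda_j\in\Lambda$. So
$$\tilde\alpha_j:=p^j(\alpha_j-v_j)-\lambda_j\in W^\perp.$$
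Writing $\tilde P(n)=\sum_j\tilde\alpha_jn^j$, we have
\begin{equation}\label{eq:split}
P(pn)=\tilde P(n)+\sum_{j=1}^k\lambda_jn^j+\sum_{j=1}^kv_j(pn)^j.
\end{equation}

The lattice $\tilde\Lambda=\Lambda\cap W^\perp$ has full rank in $W^\perp$, and its dual is the orthogonal projection of $\Lambda^*$ to $W^\perp$. For any subspace $\tilde W$ spanned by elements of $\tilde\Lambda^*$, we have
$$\det\big((W\oplus\tilde W)\cap\Lambda^*\big)=\det(W\cap\Lambda^*)\det(\tilde W\cap\tilde\Lambda^*).$$
Hence $\Phi(\tilde\Lambda)\le\Phi/\gamma$. By the induction hypothesis, there is a positive integer $n\le(\Phi/\gamma)^C\le2N\gamma^{-C}$ with
$$\dist(\tilde P(n),\tilde\Lambda)\le R+\dim V-1.$$
By \eqref{eq:gain}, $\gamma\ge H^{1/2}\ge2kd$. Thus $pn/N\le2\gamma^{8B+1-C}\le1$, and the last sum in \eqref{eq:split} has length at most $2kd\gamma^{16B+2-C}\le1$. We conclude that $pn\le\Phi^C$ and $\dist(P(pn),\Lambda)\le R+\dim V$, which completes the induction.
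\end{proof}

\end{document}
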